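\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\WP}{\mathsf{WP}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Alt}{\mathsf{Alt}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Mv}{\mathcal{M}}
\newcommand{\bigO}{\mathcal{O}}
\def\Prob{\mathop{\mathsf{Prob}}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{claim}{Claim}

\title{A gap theorem for streaming word problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the word problem of a finitely generated group has a randomized streaming
algorithm with space complexity $\bigO(\log\log n)$ only if the group is virtually nilpotent.
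Every other group needs space $\Omega(\sqrt{\log n})$. The same gap holds for distinguishers
of cancellative monoids. Such a separation was known for linear groups and for other classes
with a known gap in the growth.

The proof turns a small streaming algorithm into a local embedding into a small symmetric
group. It then uses a new diameter bound: every connected Cayley graph of $\Sym(N)$ or
$\Alt(N)$ has diameter $\exp(\bigO(\log^2 N))$. This improves the bound
$\exp(\bigO(\log^4 N\log\log N))$ of Helfgott and Seress. We obtain the optimal space bound
$\Omega(\log n)$ only under the conjecture that primitive permutation groups have polynomial
diameter.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Streaming algorithms for word problems}
Let $G$ be a group with a finite symmetric generating set $\Sigma$. Its word problem $\WP(G)$
consists of the words over $\Sigma$ that represent the identity. A streaming algorithm has
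to recognize these words in a single pass from left to right. Lohrey, L\"uck, Thumm and
Xochitemol \cite{LLTX} investigated how much memory a randomized algorithm needs for this task
on inputs of length at most $n$. For an infinite finitely generated \emph{linear} group they
proved a dichotomy \cite[Section~4.4]{LLTX}: the answer is $\Theta(\log\log n)$ if the group is
virtually nilpotent, and $\Theta(\log n)$ otherwise.

Their lower bound is $\Omega(\log\log\gamma(n/2))$, where $\gamma$ is the growth function of
$G$. They point out that Grigorchuk's gap conjecture on growth would therefore give the bound
$\Omega(\log n)$ for all groups that are not virtually nilpotent. Forms of this conjecture have
been proved for residually solvable groups \cite{Wil} and for groups acting faithfully on
regular rooted trees of finite degree \cite{EMST}. For arbitrary groups that are not virtually
nilpotent, the best bound we know of is $\gamma(n)\ge n^{(\log\log n)^c}$, due to Shalom and
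Tao \cite{ST}. It only yields the space bound $\Omega(\log\log n)$, which holds for
$\mathbb{Z}$ as well.

\subsection{A gap theorem for all groups}
Our main result separates the virtually nilpotent groups from all others.

\begin{theorem}\label{thm-main}
Let $G$ be a finitely generated group that is not virtually nilpotent. Then the randomized
streaming space complexity of $\WP(G)$ is $\Omega(\sqrt{\log n})$.
\end{theorem}

The bound holds for all large $n$, for two-sided error and for non-uniform algorithms.
Together with the results of \cite{LLTX} on virtually nilpotent groups, it gives an analogue
of Gromov's polynomial growth theorem \cite{Gro} for randomized space.

\begin{corollary}\label{coro-char}
Let $G$ be an infinite finitely generated group and let $s(n)$ be the randomized streaming
space complexity of $\WP(G)$. The following are equivalent:
\begin{itemize}
\item $G$ is virtually nilpotent,
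\item $s(n)=\Theta(\log\log n)$,
\item $\liminf_{n\to\infty}s(n)/\sqrt{\log n}=0$.
\end{itemize}
\end{corollary}

For monoids, the model of \cite{LLTX} is that of a distinguisher. It is shown there that
finitely generated cancellative monoids of polynomial growth have distinguishers with space
complexity $\bigO(\log\log n)$. We prove the converse, with the same gap.

\begin{theorem}\label{thm-monoid}
Let $M$ be a finitely generated cancellative monoid that does not have polynomial growth, and
let $\epsilon<1/2$ be a constant. Then every $\epsilon$-distinguisher for $M$ has space
complexity $\Omega(\sqrt{\log n})$.
\end{theorem}

\subsection{Diameters of permutation groups}
The size of the gap depends on diameter bounds for finite permutation groups. We write
$\diam(\Gamma)$ for the largest diameter of a connected Cayley graph of the finite group
$\Gamma$. Helfgott and Seress \cite{HS} showed
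\[
\diam(\Alt(N)),\ \diam(\Sym(N))\le\exp(\bigO(\log^4N\log\log N)),
\]
and to our knowledge this is still the best published bound; see \cite{EMST}. It would give
Theorem~\ref{thm-main} with $(\log n)^{1/4-o(1)}$. We improve it as follows.

\begin{theorem}\label{thm-diam}
The groups $\Alt(N)$ and $\Sym(N)$ have diameter $\exp(\bigO(\log^2N))$.
\end{theorem}

Unlike \cite{HS}, the proof does not use the classification of finite simple groups. The
classification enters Theorems~\ref{thm-main} and~\ref{thm-monoid} only through Mar\'oti's
theorem on primitive groups (Theorem~\ref{thm-maroti}).

\subsection{The optimal bound}
Free groups show that nothing better than $\Omega(\log n)$ can hold in
Theorem~\ref{thm-main}. We do not prove this optimal bound unconditionally, but we reduce it
to a statement about finite groups.

\begin{theorem}\label{thm-cond}
Assume that for some constant $\beta$, every primitive permutation group of degree $k$ has
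diameter at most $k^\beta$. Then Theorems~\ref{thm-main} and~\ref{thm-monoid} hold with
$\Omega(\log n)$ in place of $\Omega(\sqrt{\log n})$.
\end{theorem}

The assumption is part of a folklore conjecture on transitive groups. Eberhard, Maini,
Sabatini and Tracey \cite{EMST} derived that conjecture from Babai's conjecture on simple
groups \cite{BS}. They also showed that Babai's conjecture implies the gap conjecture for
residually finite groups. Theorem~\ref{thm-cond} does not need residual finiteness.

\subsection{Structure of the proof}
In Part~A we show that an algorithm with $N$ states for inputs of length $n$ yields
permutations of $N$ points that satisfy exactly the same relations as the generators of $G$,
up to length $\Omega(n^{1/4}/N^3)$. Part~B contains the proof of Theorem~\ref{thm-diam} and
is independent of Part~A. In Part~C we show that if the relations agree up to length
$N^{C\log N}$, then $G$ is virtually solvable. Part~D puts these results together.

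\subsection*{Related results.}
Part~A is in the spirit of the conversion of turnstile algorithms into linear sketches by Li,
Nguyen and Woodruff \cite{LNW}. That result concerns abelian groups and needs very long
streams. Our use of entropy increments to get almost invariance goes back to the theory of
random walks on groups \cite{KV}. See \cite{Bra} for the quantitative theory of local
embeddings.

In Part~B, Lemma~\ref{lemma-bochert} is Bochert's argument \cite{Boc}. The idea of finding
large setwise stabilizers by the pigeonhole principle is due to Pyber \cite{Pyb}. Both were
adapted from subgroups to sets in \cite{HS}. The new ingredient is a sharp threshold for short
elements in pointwise stabilizers (Lemma~\ref{lemma-threshold}). That symmetry forces sharp
thresholds is a familiar principle for Boolean functions \cite{BK}.

Part~C uses a quantitative form of a lemma of Milnor \cite{Mil}, together with commutators, to
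generate normal subgroups by short words. This technique is taken from \cite{Wil,EMST}.

\section{Preliminaries}

Logarithms are natural unless a base is given. Groups act on the right. We abbreviate
``finitely generated'' by f.g.

\subsection{Streaming algorithms and distinguishers}
We use the models of \cite{LLTX}. A \emph{probabilistic finite automaton} (PFA) $\A$ over
$\Sigma$ has a finite state set $Q$, an initial distribution on $Q$, and for every state and
letter a distribution of the next state. We write $\A(u)$ for the random state after reading
the word $u$.

A \emph{randomized streaming algorithm} for a language is a sequence $(\A_n)_{n\ge0}$ of PFAs
with final states such that, for large $n$, $\A_n$ classifies each word in $\Sigma^{\le n}$
with error probability at most $1/3$. Its \emph{space complexity} is
$\lceil\log_2|Q_n|\rceil$, where $Q_n$ is the state set of $\A_n$. The randomized streaming
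space complexity of the language is the least possible value.

An \emph{$\epsilon$-distinguisher} for a monoid generated by $\Sigma$ is a sequence
$(\A_n)_{n\ge 0}$ of PFAs with deterministic transitions and the following property for large
$n$. Run $\A_n$ on $u,v\in\Sigma^{\le n}$ from the same random initial state. Then the two runs
end in the same state with probability at least $1-\epsilon$ if $u$ and $v$ represent the same
element, and with probability at most $\epsilon$ otherwise.

\subsection{Groups}
Let the finite set $\Sigma$ generate $G$ as a group; it need not be symmetric. Let $F$ be the
free group with basis $\Sigma$ and let $\pi:F\to G$ be the evaluation map. We view $\Sigma^*$
as a subset of $F$.

\begin{definition}
An \emph{$m$-local embedding} of $G$ into $\Sym(N)$ is a homomorphism $\sigma:F\to\Sym(N)$
such that every $w\in F$ of length at most $m$ satisfies: $\sigma(w)=1$ if and only if
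$\pi(w)=1$.
\end{definition}

In this case the ball of radius $m/2$ in $G$ has at most $N!$ elements.

We use Schreier's lemma in the following form. If $H=\langle X\rangle$ and $K$ is a normal
subgroup of finite index, then $K$ is generated by products of at most $2\,\diam(H/K)+1$
elements of $X^{\pm1}$. For finite $H$ this implies
\begin{equation}\label{eq-schreier}
2\,\diam(H)+1\le(2\,\diam(K)+1)\,(2\,\diam(H/K)+1).
\end{equation}

\begin{theorem}[Milnor \cite{Mil}, Wolf \cite{Wol}]\label{thm-mw}
An f.g.\ virtually solvable group is virtually nilpotent or has exponential growth. An f.g.\
virtually nilpotent group has polynomial growth.
\end{theorem}

\begin{theorem}[Mar\'oti \cite{Mar}]\label{thm-maroti}
Let $\Gamma$ be a primitive permutation group of degree $N$. Then $|\Gamma|<N^{1+\log_2N}$, or
$\Gamma$ is one of four Mathieu groups, or $\Alt(a)^r\le\Gamma\le\Sym(a)\wr\Sym(r)$, where
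$N=\binom{a}{b}^r$ and $1\le b<a$.
\end{theorem}

\subsection{Functions on subsets}
For a finite set $X$, let $L^2(X)$ be the space of real functions on $X$ with the inner product
given by the uniform probability distribution. We write $[\mathcal{E}]\in\{0,1\}$ for the truth
value of $\mathcal{E}$, and $\binom{Z}{j}$ for the set of $j$-subsets of a finite set $Z$.

It is a standard fact (see e.g.\ \cite{Fil}) that $L^2(\binom{Z}{J})$ is the orthogonal sum of
the spaces $H_l$ for $0\le l\le\min\{J,|Z|-J\}$, where $H_l$ is spanned by the functions
\begin{equation}\label{eq-chi}
\chi(U)=\prod_{i=1}^l\big([a_i\in U]-[b_i\in U]\big)
\end{equation}
with pairwise different $a_1,b_1,\dots,a_l,b_l\in Z$.

\begin{lemma}\label{lemma-slice}
Let $1\le t\le j\le J\le|Z|$. Let $f\in L^2(\binom{Z}{J})$ be orthogonal to all functions
$U\mapsto[W\subseteq U]$ with $|W|=t$. For $V\in\binom{Z}{j}$ let $(Df)(V)$ be the average of
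$f(U)$ over all $J$-sets $U\supseteq V$. Then $\|Df\|^2\le(j/J)^t\|f\|^2$.
\end{lemma}

\begin{proof}
The functions $[W\subseteq U]$ with $|W|=t$ span those with $|W|<t$. Hence $f$ lies in the sum
of the $H_l$ with $l>t$. Take $\chi$ as in \eqref{eq-chi} and let $\chi'$ be the same product
on $j$-sets. The function $D\chi$ changes its sign under each transposition $(a_i\,b_i)$ and is
invariant under permutations of the remaining points. Therefore $D\chi=c_l\chi'$ with
$|c_l|\le1$, and $D\chi=0$ if $l>j$. The adjoint $D^*$ averages over $j$-subsets, so for
$l\le j$ we have
\[
D^*\chi'=\frac{j(j-1)\cdots(j-l+1)}{J(J-1)\cdots(J-l+1)}\,\chi .
\]
Thus $D^*D$ acts on $H_l$ as a scalar of absolute value at most $(j/J)^l$.
\end{proof}

\section{Part A: From streaming algorithms to local embeddings}

Fix $G$, $\Sigma$ and $\epsilon<1/2$, and let $\theta=1-2\epsilon$. In this part, implied
constants depend only on $|\Sigma|$ and $\epsilon$.

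\subsection{Testers}
The following notion covers both streaming algorithms and distinguishers.

\begin{definition}
An \emph{$n$-tester} for $G$ is a PFA $\A$ over $\Sigma$ with state set $Q$, together with a
function $\tau:Q\times G\to[0,1]$, such that for all $u\in\Sigma^{\le n}$ and $g\in G$:
\begin{itemize}
\item if $\pi(u)=g$ then $\E\,\tau(\A(u),g)\ge1-\epsilon$, and
\item if $\pi(u)\ne g$ then $\E\,\tau(\A(u),g)\le\epsilon$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemma-tester}
\begin{enumerate}
\item If $\Sigma$ is symmetric and a PFA with $N$ states solves $\WP(G)$ on $\Sigma^{\le2n}$
with error at most $\epsilon$, then $G$ has an $n$-tester with $N$ states.
\item If $n$ is large and the $n$-th automaton of an $\epsilon$-distinguisher for the monoid
$\pi(\Sigma^*)$ has $N$ states, then $G$ has an $n$-tester with $N^2$ states.
\item If $G$ has an $n$-tester with $N$ states, then $|\pi(\Sigma^{\le n})|\le(1+1/\theta)^N$.
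\end{enumerate}
\end{lemma}

\begin{proof}
For each $g\in\pi(\Sigma^{\le n})$ fix a word $v_g\in\Sigma^{\le n}$ that represents it. For all
other $g$ we set $\tau(\cdot,g)=0$. In (1), let $\tau(q,g)$ be the probability of accepting
$v_g^{-1}$ from state $q$. In (2), the tester stores the initial state $q_0$ and the current
state $q$. We set $\tau((q_0,q),g)=1$ if $v_g$ leads from $q_0$ to $q$, and $0$ otherwise.

For (3) we use Rabin's volume argument \cite{Rab}. The distributions of the states $\A(v_g)$
have pairwise $\ell^1$-distance at least $2\theta$ in $\mathbb{R}^N$. The open $\ell^1$-balls of
radius $\theta$ around them are disjoint and lie in a ball of radius $1+\theta$.
\end{proof}

\subsection{Constructing the permutations}
The transitions of a tester can be random and irreversible, and they need not respect the
relations of $G$. We therefore replace each state by the information it carries about a random
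input. This information is a distribution on $G$, and on distributions $G$ acts exactly.

\begin{theorem}\label{thm-round}
There is a constant $c>0$ such that the following holds. If $G$ has an $n$-tester with $N$
states and $m$ is an integer with $2\le m\le c\,n^{1/4}/N^3$, then $G$ has an $m$-local
embedding into $\Sym(N)$.
\end{theorem}

\begin{proof}
Let $Y$ be the set of non-negative unit vectors in $\ell^2(G)$. We identify a probability
distribution on $G$ with its pointwise square root, which lies in $Y$. The group $G$ acts
isometrically on $Y$ by $(yh)(g)=y(gh^{-1})$. We use two standard inequalities: the total
variation distance of $x,y\in Y$ is at most $\|x-y\|$, and their relative entropy is at least
$\|x-y\|^2$. Set
\[
\lambda_0=\frac{\theta}{4N},\qquad r=\frac{\theta}{10N},\qquad
d=\big\lceil 2r^{-2}\log(2/\lambda_0)\big\rceil=\bigO(N^3).
\]
For $x,y\in Y$ we have $\langle x,y\rangle=1-\|x-y\|^2/2\in[0,1]$. Hence the tensor powers in
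$\ell^2(G^d)$, on which $G$ acts diagonally, satisfy
\begin{equation}\label{eq-tensor}
\|x^{\otimes d}-y^{\otimes d}\|^2\le d\,\|x-y\|^2,\qquad
\langle x^{\otimes d},y^{\otimes d}\rangle\le\exp(-d\,\|x-y\|^2/2).
\end{equation}

Choose $a_1,\dots,a_n$ independently and uniformly from $\Sigma\cup\{\varepsilon\}$, where
$\varepsilon$ is the empty word, and feed them to the tester. Let $X_t$ be its state after
$a_1\cdots a_t$ and let $g_t=\pi(a_1\cdots a_t)$. For a state $q$ with $\Prob[X_t=q]>0$, let
$x_{t,q}\in Y$ be the conditional distribution of $g_t$ given $X_t=q$. Finally, let
\[
\xi_t=\E\big[x_{t,X_t}^{\otimes d}\big].
\]

\begin{claim}\label{claim-invariant}
There are $t<n$ and $\kappa=\bigO(Nn^{-1/4})$ with $\|\xi_ta-\xi_t\|\le\kappa$ for all
$a\in\Sigma$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-invariant}.}
Let $h_t=H(g_t\mid X_t)$ be the conditional entropy. We have $h_0=0$, and $h_n=\bigO(N)$ by
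Lemma~\ref{lemma-tester}(3). Given $X_t$, the pair $(a_{t+1},X_{t+1})$ is independent of $g_t$.
So the conditional distribution of $g_{t+1}$ given $(X_t,a_{t+1},X_{t+1})$ is
$x_{t,X_t}a_{t+1}$, and $H(g_{t+1}\mid X_t,a_{t+1},X_{t+1})=h_t$. It follows that $h_{t+1}-h_t$
is the expected relative entropy of $x_{t,X_t}a_{t+1}$ with respect to $x_{t+1,X_{t+1}}$.
Therefore
\[
\E\,\|x_{t,X_t}a_{t+1}-x_{t+1,X_{t+1}}\|^2\le h_{t+1}-h_t .
\]
Let $\eta_t$ be the average of $\xi_ta$ over $a\in\Sigma\cup\{\varepsilon\}$, and let $V_t$ be
the average of $\|\xi_ta-\eta_t\|^2$. Then $\|\eta_t\|^2=\|\xi_t\|^2-V_t$. Since $a_{t+1}$ is
independent of $X_t$, we have $\eta_t=\E[(x_{t,X_t}a_{t+1})^{\otimes d}]$. By \eqref{eq-tensor}
this gives $\|\xi_{t+1}-\eta_t\|\le\sqrt{d(h_{t+1}-h_t)}$. Both vectors have norm at most one,
so
\[
\|\xi_{t+1}\|^2\le\|\xi_t\|^2-V_t+2\sqrt{d(h_{t+1}-h_t)} .
\]
Summation and the Cauchy--Schwarz inequality give $\sum_{t<n}V_t\le1+2\sqrt{dnh_n}$. Hence some
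$t$ satisfies $V_t=\bigO(N^2n^{-1/2})$. As $\varepsilon$ is one of the choices for $a$, we get
$\|\xi_ta-\xi_t\|\le2\sqrt{(|\Sigma|+1)V_t}$ for all $a\in\Sigma$. This proves the claim.

\medskip
Fix this $t$. From now on we only consider states with $p_q:=\Prob[X_t=q]>0$, and we write
$x_q=x_{t,q}$.

\begin{claim}\label{claim-moves}
For every $h\in G\setminus\{1\}$ there is a state $q$ with $p_q\ge\lambda_0$ and
$\|x_qh-x_q\|\ge\theta/2$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-moves}.}
Conditioning on the input shows $\E\,\tau(X_t,g_t)\ge1-\epsilon$ and
$\E\,\tau(X_t,g_th)\le\epsilon$. So $(X_t,g_t)$ and $(X_t,g_th)$ have total variation distance
at least $\theta$, which implies $\sum_qp_q\|x_qh-x_q\|\ge\theta$. The states with
$p_q<\lambda_0$ contribute at most $\sqrt2\,N\lambda_0<\theta/2$. This proves the claim.

\medskip
Define $\phi:Y\to[0,1]$ by
\[
\phi(y)=\langle\xi_t,y^{\otimes d}\rangle=\sum_qp_q\langle x_q,y\rangle^d .
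\]
Then $\phi(x_q)\ge p_q$. By Claim~\ref{claim-invariant},
\begin{equation}\label{eq-phi}
|\phi(ya)-\phi(y)|\le\kappa\qquad\text{for all }y\in Y,\ a\in\Sigma^{\pm1}.
\end{equation}
For $\lambda\in[\lambda_0/2,\lambda_0]$ let $U_\lambda=\{y\in Y:\phi(y)\ge\lambda\}$. We turn
$U_\lambda$ into a graph by joining points of distance at most $2r$.

By \eqref{eq-tensor} and the choice of $d$, the set $U_\lambda$ is covered by the closed balls
$B_q$ of radius $r$ around the points $x_q$. Each set $B_q\cap U_\lambda$ is a clique. So
$U_\lambda$ has at most $N$ connected components. Moreover, a shortest path has at most two
vertices in each ball. Hence two points of the same component have distance less than
$4rN<\theta/2$.

\begin{claim}\label{claim-stable}
Let $L=\lambda_0/(4N+2)$. There is an interval
$[\mu,\mu+L]\subseteq[\lambda_0/2,\lambda_0]$ such that for every $\lambda$ in it, the
inclusion $U_\lambda\subseteq U_\mu$ induces a bijection on components.
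\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-stable}.}
Let $b(\lambda)$ be the number of states $q$ for which $B_q$ meets $U_\lambda$, and let
$e(\lambda)$ be the number of components of $U_\lambda$. Let $\lambda'\le\lambda$. A component
of $U_{\lambda'}$ that misses $U_\lambda$ contains a non-empty set $B_q\cap U_{\lambda'}$, and
then $B_q$ misses $U_\lambda$. So there are at most $b(\lambda')-b(\lambda)$ such components.
For $\Psi=2b-e$ we obtain
\[
\Psi(\lambda')-\Psi(\lambda)\ge b(\lambda')-b(\lambda)\ge0 .
\]
If $\Psi(\lambda')=\Psi(\lambda)$, then $b(\lambda')=b(\lambda)$ and $e(\lambda')=e(\lambda)$,
so the map on components is surjective and hence bijective. Now cut
$[\lambda_0/2,\lambda_0]$ into $2N+1$ closed intervals of length $L$. The function $\Psi$ is
monotone with values in $\{0,\dots,2N\}$, so it is constant on one of them. This proves the
claim.

\medskip
We have $L\ge\theta/(24N^2)$. For a small enough constant $c$, the assumption on $m$ therefore
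gives $m\kappa\le L$. Let $\Omega$ be the set of components of $U_\mu$ and write $[y]$ for the
component of $y$. For $a\in\Sigma^{\pm1}$ define a map $\sigma(a):\Omega\to\Omega$ by
\[
[y]\,\sigma(a)=[ya]\qquad\text{for }y\in U_{\mu+\kappa}.
\]
This is well defined. Indeed, by Claim~\ref{claim-stable} every component meets
$U_{\mu+\kappa}$ in a non-empty connected set, and by \eqref{eq-phi} translation by $a$ maps
paths in $U_{\mu+\kappa}$ to paths in $U_\mu$. Induction with \eqref{eq-phi} now gives
\begin{equation}\label{eq-action}
[y]\,\sigma(b_1)\cdots\sigma(b_l)=[y\,\pi(b_1\cdots b_l)]
\end{equation}
for all $y\in U_{\mu+L}$, $l\le m$ and $b_1,\dots,b_l\in\Sigma^{\pm1}$.

Every component meets $U_{\mu+L}$. So by \eqref{eq-action}, every word of length at most $m$
that is trivial in $G$ acts trivially on $\Omega$. In particular $\sigma(a^{-1})$ is the
inverse of $\sigma(a)$, and $\sigma$ extends to a homomorphism $F\to\Sym(\Omega)$.

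Finally, let $w$ have length at most $m$ and $\pi(w)\ne1$. Take the state $q$ that
Claim~\ref{claim-moves} provides for $h=\pi(w)$. Then $x_q\in U_{\mu+L}$, and $x_qh$ is too far
from $x_q$ to lie in the same component. By \eqref{eq-action}, $\sigma(w)\ne1$. Since
$|\Omega|\le N$, the theorem follows.
\end{proof}

\section{Part B: The diameter of the symmetric group}

Let $|\Omega|=N$ be large, let $\Gamma$ be $\Alt(\Omega)$ or $\Sym(\Omega)$, and let $S$ be a
symmetric generating set of $\Gamma$. Lengths refer to $S$. A \emph{$k$-tuple} is always a tuple
of $k$ different points of $\Omega$. The \emph{distance} between two $k$-tuples is the least
length of an element that maps the first to the second. For $k\le N-2$, let $\rho(k)$ be the
least $r$ such that some $k$-tuple is within distance $r$ of at least half of all $k$-tuples.
Since $\Gamma$ is $k$-transitive, $\rho(k)\le N^k$.

Our goal is to bound $\rho(k')$ in terms of $\rho(k)$, where $k'$ exceeds $k$ by about
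$k\log k/\log N$, while losing only a factor that is polynomial in $k$.

\subsection{Local 3-cycles}

\begin{lemma}[Bochert]\label{lemma-bochert}
Let $|T|=J$ and $A\subseteq\Sym(T)$ with $|A|>J!/\lceil J/2\rceil!$. Then there are
$g,h\in AA^{-1}$ whose commutator is a $3$-cycle.
\end{lemma}

\begin{proof}
Call $\Delta\subseteq T$ a base if no two elements of $A$ agree on $\Delta$. Let $\Delta$ be a
base of minimal size. Then $|A|\le J!/(J-|\Delta|)!$, which implies $|\Delta|>J/2$. So
$T\setminus\Delta$ is not a base, and some $g\in AA^{-1}\setminus\{1\}$ has its support in
$\Delta$. Choose a point $x$ moved by $g$. As $\Delta\setminus\{x\}$ is not a base, some
$h\in AA^{-1}\setminus\{1\}$ fixes it pointwise. This $h$ moves $x$, because $\Delta$ is a base.
The supports of $g$ and $h$ intersect exactly in $x$, so their commutator is a $3$-cycle.
\end{proof}

\begin{lemma}\label{lemma-local}
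Let $k\le N-2$ and $k<J\le N$ with $4N^{J-k}<\lceil J/2\rceil!$. Then for at least one third of
all $J$-subsets $T\subseteq\Omega$, some element of length at most $8\rho(k)$ preserves $T$ and
acts on it as a $3$-cycle.
\end{lemma}

\begin{proof}
Fix a $k$-tuple $\bar b$ that attains $\rho(k)$. Call a $J$-tuple \emph{covered} if its first $k$
entries form a tuple within distance $\rho(k)$ of $\bar b$. At least half of all $J$-tuples are
covered. Hence, for at least one third of all $J$-sets $T$, at least $J!/4$ orderings of $T$ are
covered. Fix such a set $T$.

Every covered ordering is mapped to one of the at most $N^{J-k}$ extensions of $\bar b$ by an
element of length at most $\rho(k)$. So there are more than $J!/\lceil J/2\rceil!$ such elements
$g_1,g_2,\dots$ that map different orderings of $T$ to one and the same tuple. The elements
$g_ig_1^{-1}$ preserve $T$ and induce pairwise different permutations of $T$. Apply
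Lemma~\ref{lemma-bochert} to these permutations. The resulting $g$ and $h$ are induced by
elements $g_ig_{i'}^{-1}$, which have length at most $2\rho(k)$.
\end{proof}

\subsection{A sharp threshold}
A \emph{$j$-move} is a triple $(x,y,U)$, where $U$ is a $j$-subset of $\Omega$ and $x,y$ are
different points outside $U$. Its \emph{cost} is the least length of an element that fixes $U$
pointwise and maps $x$ to $y$. Let $\Mv_j$ be the set of $j$-moves, and let $\delta_j(r)$ be the
fraction of them that have cost at most $r$.

The next lemma says that if a small fraction of the $J$-moves is cheap, then almost all
$j$-moves are cheap for a slightly smaller $j$. It is important that the cost only grows by an
additive term.

\begin{lemma}\label{lemma-threshold}
Let $1\le t\le j\le J\le N-4$, let $R\ge1$ be an integer, and let $\delta_J(r)\ge\alpha>0$. Then
\[
1-\delta_j(r+2R)\le\frac{1}{\alpha^2}
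\left(\frac{4N^{3t+6}}{R}+2\Big(\frac{j}{J}\Big)^t\right).
\]
\end{lemma}

\begin{proof}
There is $r'\in\{r,r+2,\dots,r+2R-2\}$ with $\delta_J(r'+2)-\delta_J(r')\le1/R$. Let
$f\in L^2(\Mv_J)$ be the indicator function of the moves of cost at most $r'$. Its mean
$\bar f$ is at least $\alpha$. Applying a generator $s\in S$ to a move increases its cost by at
most $2$, because we can conjugate by $s$. Therefore the translate $f^s$ satisfies
\begin{equation}\label{eq-almost}
\|f^s-f\|^2\le2/R\qquad\text{for all }s\in S.
\end{equation}

Consider the $\Gamma$-equivariant map $\Lambda:L^2(\Mv_t)\to L^2(\Mv_J)$ with
\[
(\Lambda\psi)(x,y,U)=\sum_{W\subseteq U,\ |W|=t}\psi(x,y,W).
\]
It maps constants onto constants, and functions of mean zero to functions of mean zero. Write
$f=\bar f+f_1+f_2$, where $f_1$ has mean zero and lies in the image of $\Lambda$, and $f_2$ is
orthogonal to this image.

We first bound $f_1$. Let $\psi\in L^2(\Mv_t)$ have mean zero and satisfy
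$\|\psi^s-\psi\|\le\eta$ for all $s\in S$. Then the values of $\psi$ at adjacent vertices of the
Schreier graph on $\Mv_t$ differ by at most $|\Mv_t|^{1/2}\eta$. This graph is connected, since
$\Gamma$ is $(t+2)$-transitive. Hence $\|\psi\|\le|\Mv_t|^{3/2}\eta$.

By the polar decomposition of $\Lambda$, the functions of mean zero in its image embed
isometrically and equivariantly into the functions of mean zero on $\Mv_t$. So the same estimate
applies to $f_1$. The projection $f\mapsto f_1$ commutes with $\Gamma$, so \eqref{eq-almost}
also holds for $f_1$. With $|\Mv_t|\le N^{t+2}$ we get
\[
\|f_1\|^2\le 2N^{3t+6}/R .
\]

Now define $D:L^2(\Mv_J)\to L^2(\Mv_j)$ by averaging over the $J$-sets
$U\subseteq\Omega\setminus\{x,y\}$ that contain a given $j$-set, with $x$ and $y$ kept fixed.
This operator has norm one. For each pair $(x,y)$, the function $f_2(x,y,\cdot)$ satisfies the
assumption of Lemma~\ref{lemma-slice} with $Z=\Omega\setminus\{x,y\}$. Thus
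$\|Df_2\|^2\le(j/J)^t$.

If a $j$-move $(x,y,V)$ has cost greater than $r'$, then so does every $(x,y,U)$ with
$U\supseteq V$. Hence $Df$ vanishes on all such moves, and we obtain
\[
(1-\delta_j(r'))\,\alpha^2\le\|Df-\bar f\|^2\le2\|f_1\|^2+2\|Df_2\|^2 .
\]
The lemma follows since $r'\le r+2R$.
\end{proof}

\begin{lemma}\label{lemma-route}
If $k\le N-2$ and $\delta_{k-1}(r)\ge1-1/(4k)$, then $\rho(k)\le2kr$.
\end{lemma}

\begin{proof}
Replacing one entry of a $k$-tuple by a point outside the tuple is a $(k-1)$-move. Any $k$-tuple
$\bar x$ can be transformed into any $k$-tuple $\bar y$ by at most $2k$ such moves. Indeed, for
$i=1,\dots,k$, first replace $y_i$ by an unused point if it occurs at a later position, and then
put $y_i$ at position $i$ unless it is already there.

Apply a uniformly random $h\in\Sym(\Omega)$ to this sequence of moves. Each move becomes
uniformly distributed in $\Mv_{k-1}$. So with probability at least $1/2$ all of them have cost
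at most $r$, and then $\bar x^h$ and $\bar y^h$ are within distance $2kr$. Averaging over
$\bar x$ and $\bar y$ shows that at least half of all pairs of $k$-tuples are within distance
$2kr$. Hence some $k$-tuple is within this distance of at least half of all $k$-tuples.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-diam}}
Let $t=\lceil400\log N\rceil$ and $R=N^{3t+16}$. For $t\le k\le3N/5$ define
\[
i=i(k)=\left\lfloor\frac{k\log k}{10\log N}\right\rfloor .
\]
Since $N$ is large, so is $k$, and we have $2\le k\log k/(20\log N)\le i\le k/10$.

\begin{claim}\label{claim-step}
For $t\le k\le 3N/5$ we have $\rho(k+i)\le k^2\max\{\rho(k),R\}$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-step}.}
We have $k+3i\le0.78N$ and $4N^{3i}\le4k^{0.3k}<\lceil k/2\rceil!$. So Lemma~\ref{lemma-local}
applies to sets of size $k+3i$. Choose a random set $T$ of this size and a random triple
$(x,y,z)$ of different points in $T$. With probability at least $(k+3i)^{-3}$, an element of
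length at most $8\rho(k)$ acts on $T$ as the $3$-cycle $(x\,y\,z)$. The move
$(x,y,T\setminus\{x,y,z\})$ is uniformly distributed in $\Mv_J$ for $J=k+3i-3$. Therefore
\[
\delta_J(8\rho(k))\ge(2k)^{-3}.
\]
Let $j=k+i-1$. Then $J-j\ge i$ and $J\le2k$, so $(j/J)^t\le\exp(-ti/(2k))\le k^{-10}$.
Lemma~\ref{lemma-threshold} gives
\[
1-\delta_j(8\rho(k)+2R)\le64k^6\,(4N^{-10}+2k^{-10})\le\frac{384}{k^4}\le\frac{1}{4(k+i)} .
\]
By Lemma~\ref{lemma-route}, $\rho(k+i)\le2(k+i)(8\rho(k)+2R)\le22k\max\{\rho(k),R\}$. This
proves the claim.

\medskip
Let $k_0=t$ and $k_{a+1}=k_a+i(k_a)$, and stop at the first $k_e>3N/5$. For $a<e$ we have
\[
\log k_{a+1}\ge\log k_a+\log\Big(1+\frac{\log k_a}{20\log N}\Big)
\ge\Big(1+\frac{1}{40\log N}\Big)\log k_a .
\]
Since $k_e\le N$, summing the geometric series gives $\sum_{a<e}\log k_a\le40\log^2N$. Together
with $\rho(k_0)\le N^t\le R$, Claim~\ref{claim-step} yields
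\[
\rho(k_e)\le R\exp(80\log^2N)=\exp(\bigO(\log^2N)).
\]

We have $4N^{N-k_e}\le4N^{2N/5}<\lceil N/2\rceil!$. So Lemma~\ref{lemma-local} with $J=N$ shows
that $\Gamma$ contains a $3$-cycle of length at most $8\rho(k_e)$. Every other $3$-cycle is
conjugate to it by an element of length at most $N^3$. Finally, every element of $\Gamma$ is a
product of at most $N$ $3$-cycles and at most one generator. This proves
Theorem~\ref{thm-diam}.\qed

\begin{corollary}\label{coro-primitive}
Every primitive permutation group $\Gamma$ of degree $N\ge2$ has diameter
$\exp(\bigO(\log^2N))$.
\end{corollary}

\begin{proof}
In the first two cases of Theorem~\ref{thm-maroti} we use $\diam(\Gamma)\le|\Gamma|$. In the
third case we have $a^r\le N$, and $\Alt(a)^r$ has index at most $2^rr!$ in $\Gamma$. Repeated
use of \eqref{eq-schreier} gives
\[
\diam(\Gamma)\le(2^{r+1}r!+1)\,(2\,\diam(\Alt(a))+1)^r .
\]
Now apply Theorem~\ref{thm-diam} and note that $r\le\log_2N$ and $r\log^2a\le\log^2N$.
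\end{proof}

\section{Part C: Local embeddings into small symmetric groups}

The image of a local embedding may be intransitive and may have a very large diameter. The next
theorem shows that only the diameters of primitive groups matter.

\begin{theorem}\label{thm-solvable}
Let $N\ge2$ and $\beta\ge1$ be such that every primitive group of degree $k\le N$ has diameter
at most $k^\beta$. If the f.g.\ group $G$ has an $m$-local embedding $\sigma$ into $\Sym(N)$ with
$m\ge N^{\beta+20}$, then $G$ is virtually solvable.
\end{theorem}

\begin{proof}
Let $F$ act on $N$ points via $\sigma$. Set $\ell=N^2$ and $B=16N^{\beta+12}$, so that
$2\ell B\le m$. For a finite set $Y\subseteq F$, let $\|Y\|$ be the largest length of a word in
$Y$. Call a finite subset $Y$ of a subgroup $H\le F$ \emph{large in $H$} if the quotient of
$\pi(H)$ by the normal closure of $\pi(Y)$ is virtually solvable. We will construct a large
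subset of $F$ that consists of short words and fixes all $N$ points.

In the following three claims, $H\le F$ is generated by a set $X$ with $\|X\|\le L$, where
$L\ge1$.

\begin{claim}\label{claim-milnor}
Let $Y\subseteq H$ with $\|Y\|+2\ell L\le B$. Then there is a set $Y'$ of $H$-conjugates of
elements of $Y$ such that $\|Y'\|\le\|Y\|+2\ell L$ and $\pi(Y')$ generates the normal closure of
$\pi(Y)$ in $\pi(H)$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-milnor}.}
Let $Y_j$ consist of the conjugates of elements of $Y$ by products of at most $j$ elements of
$X^{\pm1}$, and let $A_j=\langle\pi(Y_j)\rangle$. If $A_{j-1}=A_j$ for some $j\le\ell$, then
$A_j$ is normal in $\pi(H)$ and we take $Y'=Y_j$.

Otherwise choose $z_j\in Y_j$ with $\pi(z_j)\notin A_{j-1}$ for $1\le j\le\ell$. The $2^\ell$
words $z_1^{e_1}\cdots z_\ell^{e_\ell}$ with $e_j\in\{0,1\}$ are pairwise different in $G$, as
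one sees by considering the last exponent in which two of them differ. They have length at most
$\ell B\le m/2$. Hence $2^{N^2}\le N!$, which is false. This proves the claim.

\begin{claim}\label{claim-combine}
Let $\Delta_1,\dots,\Delta_r$ be $H$-invariant sets of points. For each $i$, let $Y_i$ be large
in $H$, fix $\Delta_i$ pointwise, and satisfy $\|Y_i\|\le L'$. If $4r^2(L'+3\ell L)\le B$, then
there is a set $Y$ that is large in $H$, fixes all $\Delta_i$ pointwise, and satisfies
$\|Y\|\le4r^2(L'+3\ell L)$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-combine}.}
We first combine two sets. Take $Y_1'$ and $Y_2'$ from Claim~\ref{claim-milnor}, and let
$A_i=\langle\pi(Y_i')\rangle$ and $Y=\{[y_1,y_2]:y_1\in Y_1',\,y_2\in Y_2'\}$. Since both
$\Delta_i$ are $H$-invariant, $Y$ fixes $\Delta_1\cup\Delta_2$ pointwise.

The normal closure of $\pi(Y)$ in $\pi(H)$ is $[A_1,A_2]$. The group $\pi(H)/(A_1\cap A_2)$ is
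virtually solvable, since it embeds into $\pi(H)/A_1\times\pi(H)/A_2$. Moreover,
$(A_1\cap A_2)/[A_1,A_2]$ is abelian. So $Y$ is large in $H$. Its length satisfies
\[
\|Y\|+3\ell L\le4(L'+2\ell L)+3\ell L\le4(L'+3\ell L).
\]

For general $r$ we combine the sets in pairs, in $\lceil\log_2r\rceil$ rounds. We have
$4^{\lceil\log_2r\rceil}\le4r^2$. This gives the length bound and also shows that
Claim~\ref{claim-milnor} is applicable in every round. This proves the claim.

\begin{claim}\label{claim-orbit}
Let $\Delta$ be an $H$-orbit of size $k$, and assume $\ell k^{\beta+8}L\le B$. Then there is a
set $Y$ that is large in $H$, fixes $\Delta$ pointwise, and satisfies
$\|Y\|\le\ell k^{\beta+8}L$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim-orbit}.}
We use induction on $k$, for all $H$ and $L$. If $k=1$, take $Y=X$. If $k\ge2$, choose a system
of $k_1\ge2$ blocks in $\Delta$ (possibly singletons) on which $H$ acts primitively. Let $K$ be
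the kernel of the action on these blocks. It has $r\ge k_1$ orbits in $\Delta$. They all have
size $k/r$, because $K$ is normal in $H$.

By Schreier's lemma, $K$ is generated by words of length at most
$(2k_1^\beta+1)L\le L_1:=3r^\beta L$. Let $L'=\ell(k/r)^{\beta+8}L_1$. Since $r\ge2$, we have
\[
4r^2(L'+3\ell L_1)\le16r^2L'=48r^{-6}\,\ell k^{\beta+8}L\le\ell k^{\beta+8}L\le B .
\]
So we can apply the induction hypothesis to $K$ and each of its $r$ orbits, and then apply
Claim~\ref{claim-combine} to $K$. We get a set $Y$ of the required length that fixes $\Delta$
pointwise and is large in $K$. As $K$ has finite index in $H$, the set $Y$ is large in $H$ too.
This proves the claim.

\medskip
Now take $H=F$ and $L=1$. There are at most $N$ orbits. For each of them,
Claim~\ref{claim-orbit} gives a large set with words of length at most $N^{\beta+10}$. We have
$4N^2(N^{\beta+10}+3\ell)\le B$. So Claim~\ref{claim-combine} gives a set $Y$ that is large in
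$F$ and satisfies $\sigma(Y)\subseteq\{1\}$ and $\|Y\|\le B\le m$. Since $\sigma$ is an $m$-local
embedding, $\pi(Y)\subseteq\{1\}$. Hence $G=\pi(F)$ is virtually solvable.
\end{proof}

\begin{corollary}\label{coro-lef}
Let $G$ be f.g.\ and not virtually nilpotent. There is a constant $C=C(G,\Sigma)$ such that for
all $N$ and $\beta$ as in Theorem~\ref{thm-solvable}, every $m$-local embedding of $G$ into
$\Sym(N)$ satisfies $m\le CN^{\beta+20}$.
\end{corollary}

\begin{proof}
If $G$ is not virtually solvable, this follows from Theorem~\ref{thm-solvable}. Otherwise $G$
has exponential growth by Theorem~\ref{thm-mw}. Its ball of radius $m/2$ has at most $N!$
elements, so $m=\bigO(N\log N)$.
\end{proof}

\section{Part D: Lower bounds}

\begin{theorem}\label{thm-tester}
Let $G$ be f.g.\ and not virtually nilpotent, and fix $\epsilon<1/2$. Then every $n$-tester for
$G$ with $N$ states satisfies $\log N=\Omega(\sqrt{\log n})$. Under the assumption of
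Theorem~\ref{thm-cond}, it satisfies $\log N=\Omega(\log n)$.
\end{theorem}

\begin{proof}
For $n\ge1$ we have $N\ge2$, because $G$ is non-trivial. Take $\beta$ as in
Theorem~\ref{thm-solvable} and let $m=\lfloor c\,n^{1/4}/N^3\rfloor$, with $c$ from
Theorem~\ref{thm-round}. Either $m<2$, or Theorem~\ref{thm-round} and Corollary~\ref{coro-lef}
give $m\le CN^{\beta+20}$. In both cases
\[
n=\bigO(N^{4\beta+92}),
\]
with an implied constant that does not depend on $N$ or $\beta$. By
Corollary~\ref{coro-primitive} we can take $\beta=\bigO(\log N)$, which gives
$\log n=\bigO(\log^2N)$. If $\beta$ is a constant, we get $\log n=\bigO(\log N)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-main}, \ref{thm-monoid} and~\ref{thm-cond}]
By Lemma~\ref{lemma-tester}(1), the automaton $\A_n$ of a randomized streaming algorithm for
$\WP(G)$ yields an $\lfloor n/2\rfloor$-tester with the same states. So the statements about
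groups follow from Theorem~\ref{thm-tester}.

Now let $M$ be a cancellative monoid with finite generating set $\Sigma$ that does not have
polynomial growth.

\medskip\noindent
\emph{Case 1.} There are $a,b\in M$ with $aM\cap bM=\emptyset$. By left-cancellativity, $a$ and
$b$ generate a free submonoid, so the growth function $\gamma$ of $M$ is exponential. Every
$\epsilon$-distinguisher has space complexity $\Omega(\log\log\gamma(n))$
\cite[Section~4.1]{LLTX}, which is $\Omega(\log n)$ here.

\medskip\noindent
\emph{Case 2.} We have $aM\cap bM\ne\emptyset$ for all $a,b\in M$. By Ore's theorem
\cite[Section~1.10]{CP}, a cancellative monoid with this property embeds into a group $G$. We
may assume that $\Sigma$ generates $G$ as a group. Since $M$ does not have polynomial growth,
$G$ is not virtually nilpotent by Theorem~\ref{thm-mw}. The bounds follow from
Lemma~\ref{lemma-tester}(2) and Theorem~\ref{thm-tester}.
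\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro-char}]
For infinite f.g.\ virtually nilpotent groups, $s(n)=\Theta(\log\log n)$ is shown in
\cite[Sections~3.3 and~4.4]{LLTX}. The second condition clearly implies the third, and the third
implies the first by Theorem~\ref{thm-main}.
\end{proof}

\begin{remark}
The randomized streaming space complexity of the word problem is not a quasi-isometry invariant
\cite{LLTX}. By Corollary~\ref{coro-char} and Gromov's theorem \cite{Gro}, the property of having
complexity $\bigO(\log\log n)$ is one.
\end{remark}

\section{Open problems}

\subsection*{The optimal gap.}
Does every f.g.\ group that is not virtually nilpotent need space $\Omega(\log n)$? Parts~A
and~C lose only polynomial factors, so in our proof the square root comes entirely from
Corollary~\ref{coro-primitive}. By Theorem~\ref{thm-cond}, polynomial diameter bounds for
primitive groups would give a positive answer.

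\subsection*{Diameters.}
The proof of Theorem~\ref{thm-diam} loses a factor $N^{\Theta(\log N)}$ in two places. One is
the trivial estimate for the action on $\bigO(\log N)$-tuples, which starts the induction and is
used in Lemma~\ref{lemma-threshold}. The other is the product of the factors $k^2$ from
Claim~\ref{claim-step}. Can these losses be avoided?

\end{document}
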